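\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{question}[theo]{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\wt}{\widetilde}
\newcommand{\op}{\operatorname}
\newcommand{\sca}[2]{\langle #1 | #2\rangle}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\AdS}{AdS}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Diverging quasi-Fuchsian AdS representations]{Diverging quasi-Fuchsian AdS representations split the group}
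\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quasi-Fuchsian representations of a group $\Gamma$ into $\SO_0(2,n)$ fill connected components of the representation variety, by a theorem of Barbot. We prove that for $n\geq 3$ their moduli space is compact unless $\Gamma$ splits over a uniform lattice of $\SO_0(1,n-1)$. In particular it is compact for every non-Haken $3$-manifold. The paper also contains:

-- A proof that, for $n\geq 4$, every algebraic degeneration is concentrated along hyperbolic hypersurfaces, as bending is,

-- A universal comparison between the holonomy of a spacetime and the two $\op{CAT}(-1)$ metrics of a convex Cauchy hypersurface,

-- A proof, at nonsingular points of the representation variety, of Kapovich's conjecture that a closed hyperbolic $3$-manifold which deforms in $\SO(1,4)$ contains an embedded quasi-Fuchsian surface.
\end{abstract}

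\maketitle

\section{Introduction}

Let $\Gamma$ be a torsion-free group. A representation $\rho:\Gamma\to\SO_0(2,n)$ is \emph{quasi-Fuchsian} if it is the holonomy of a maximal globally hyperbolic, spatially compact spacetime locally modelled on $\AdS_{n+1}$, and if its limit set $\Lambda_\rho\subset\Ein_n$ is acausal. It is \emph{Fuchsian} if its image is conjugate to a uniform lattice of $\SO_0(1,n)$. Barbot and M\'erigot \cite{Bar07,BM} showed that quasi-Fuchsian representations are Anosov. Barbot \cite{Bar15} then proved that they fill connected components of $\Hom(\Gamma,\SO_0(2,n))$; see \cite{BK} for a generalization. We denote by $\cQ_n(\Gamma)$ the space of their $\OO(2,n)$-conjugacy classes.

For $n=2$ this space is described by two copies of Teichm\"uller space \cite{Mess}. For $n\geq3$ there are constructions: bending along a totally geodesic hypersurface \cite{JM}, reflection groups \cite{LM}, and Gromov--Thurston manifolds \cite{MST}. The last two show that $\Gamma$ need not be a lattice, and which lattices deform is itself an open problem \cite[\S~5]{Open}. Since a quasi-Fuchsian representation cannot degenerate inside the representation variety, the only way out of $\cQ_n(\Gamma)$ is to go to infinity. To our knowledge, no restriction was known on when this can happen. Our main result says that it always requires a hyperbolic hypersurface.

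Call \emph{hypersurface group} a group isomorphic to a torsion-free uniform lattice of $\SO_0(1,n-1)$. A group \emph{splits over} $D$ if it is a nontrivial amalgam or an HNN extension over $D$.

\begin{theo}\label{t.main}
Let $n\geq3$. If $\cQ_n(\Gamma)$ is not compact, then $\Gamma$ splits over a hypersurface group. If $n=3$, more precisely, $\Gamma$ is the fundamental group of a closed hyperbolic $3$-manifold containing a closed embedded quasi-Fuchsian surface.
\end{theo}

For $n\geq4$ we describe the degeneration itself. A \emph{diverging arc} is a family $(\rho_t)_{0<t<\epsilon}$ of quasi-Fuchsian representations whose matrix entries are convergent Laurent series in $t$, and which leaves every compact subset of $\cQ_n(\Gamma)$ as $t\to0$. Such arcs exist whenever $\cQ_n(\Gamma)$ is not compact.

\begin{theo}\label{t.graph}
Let $n\geq4$ and let $(\rho_t)$ be a diverging arc. Then $\Gamma$ has a nontrivial decomposition as a finite graph of groups such that:
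\begin{enumerate}
\item the edge groups are hypersurface groups,
\item on each vertex group, $\rho_t$ converges up to conjugacy to a discrete and faithful representation,
\item on a finite index subgroup of each edge group, $\rho_t$ converges up to conjugacy to a representation into $\RR^*\times\OO(1,n-1)$ which acts properly and cocompactly on $\HH^{n-1}$.
\end{enumerate}
\end{theo}

In rank one, divergence produces an action on a tree \cite{CS,MS1,Bes,Pau88}. In higher rank it produces an action on a building \cite{Pau97,Par,BIPP}, which in general gives no splitting: triangle groups do not split, yet many of them have noncompact Hitchin components in $\op{SL}_3(\RR)$. We pass from the building to a tree in two ways. For $n\geq4$ we use Poincar\'e duality and a criterion of Kropholler and Roller. For $n=3$ this fails, and we use instead the observation of \cite{Bar07} that convex Cauchy hypersurfaces are locally $\op{CAT}(-1)$. The point is that two such metrics suffice to control the holonomy. Let $\lambda_\rho(\gamma)$ be the logarithm of the spectral radius of $\rho(\gamma)$.

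\begin{theo}\label{t.length}
Let $n\geq2$, let $\rho$ be quasi-Fuchsian, and let $\Sigma$ be a smooth Cauchy hypersurface with definite second fundamental form. Let $\ell(\gamma)$ and $\ell^*(\gamma)$ be the lengths of the closed geodesics representing $\gamma$ for the first and third fundamental forms of $\Sigma$. Then
\[ \max(\ell(\gamma),\ell^*(\gamma))\;\leq\;\lambda_\rho(\gamma)\;\leq\;800\,\max(\ell(\gamma),\ell^*(\gamma)). \]
\end{theo}

For $n=2$, related properness statements underlie the prescription of metrics on convex Cauchy surfaces; see \cite{Dia,PSS}.

These results have a consequence in hyperbolic geometry. Kapovich \cite{Kap} conjectured that the holonomy of a closed hyperbolic $3$-manifold deforms nontrivially in $\SO(1,4)$ if and only if the manifold contains an embedded quasi-Fuchsian surface. Scannell \cite{Sca02} disproved the ``if'' part. As far as we know the ``only if'' part has remained open. We prove it at nonsingular points, with an analogue in every dimension.

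\begin{theo}\label{t.conformal}
Let $\Gamma\subset\SO_0(1,n)$ be a torsion-free uniform lattice, $n\geq3$. Assume that the inclusion of $\Gamma$ in $\SO_0(1,n+1)$ is not locally rigid, and that it is a nonsingular point of the reduced variety $\Hom(\Gamma,\OO(n+2,\CC))$. Then $\cQ_n(\Gamma)$ is not compact, so that the conclusions of Theorem~\ref{t.main} hold.
\end{theo}

Nonsingularity holds when all infinitesimal deformations are integrable. It also follows from non-rigidity when $\dim H^1(\Gamma;\RR^{1,n})=1$. The singular case is not settled here.

\section{A criterion for splitting}\label{s.criterion}

In this section $\Gamma$ is the fundamental group of a closed oriented aspherical manifold of dimension $n\geq4$. Actions on simplicial complexes are such that the stabilizer of a simplex fixes it pointwise. The trivial group counts as cyclic.

\begin{prop}\label{p.criterion}
Let $\Gamma$ act without fixed point on a complete $\op{CAT}(0)$ simplicial complex $X$ of dimension $2$. Assume that:
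\begin{enumerate}
\item[(a)] stabilizers of triangles are cyclic,
\item[(b)] every edge stabilizer $D$ with $H_{n-1}(D;\QQ)\neq0$ is a hypersurface group.
\end{enumerate}
Then $\Gamma$ acts minimally and without fixed point on a simplicial tree $T$ with the following properties. Each vertex stabilizer of $T$ fixes a point of $X$. Each edge stabilizer of $T$ is a hypersurface group, commensurable with an edge stabilizer of $X$.
\end{prop}

For any $\Gamma$-set $E$, Poincar\'e duality and Shapiro's lemma give
\begin{equation}\label{e.duality}
H^k(\Gamma;\QQ[E])\cong\bigoplus_{e\in\Gamma\backslash E}H_{n-k}(\Gamma_e;\QQ).
\end{equation}
The same formula holds for a hypersurface group, with $n-1$ in place of $n$.

Let $Y$ be $X$ or a $\Gamma$-tree. Denote by $C_i(Y)$ its rational chains, and by $\wt C_0(Y)$ the $0$-chains of sum zero. For a vertex $v$, the cocycle $g\mapsto gv-v$ defines a class $b_Y\in H^1(\Gamma;\wt C_0(Y))$. Its restriction to a subgroup $H$ vanishes exactly when $H$ fixes a $0$-chain of sum one, that is, when $H$ has a finite orbit of vertices. Since $Y$ is $\op{CAT}(0)$,
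\begin{equation}\label{e.fixed}
b_Y|_H=0\iff H\text{ fixes a point of }Y.
\end{equation}
If $Y$ is the Bass--Serre tree of a splitting over $D$, then $\wt C_0(Y)\cong C_1(Y)\cong\QQ[\Gamma/D]$. Hence, by \eqref{e.duality} and \eqref{e.fixed},
\begin{equation}\label{e.top}
\Gamma\text{ splits over }D\;\Longrightarrow\;H_{n-1}(D;\QQ)\neq0.
\end{equation}

\begin{defi}
Let $D\subset\Gamma$ be a hypersurface group, so that $H^1(\Gamma;\QQ[\Gamma/D])$ has dimension one. A subgroup $H$ \emph{avoids} $D$ if the restriction map from this space to $H^1(H;\QQ[\Gamma/D])$ is zero.
\end{defi}

We use the following form of the splitting theorem for Poincar\'e duality groups.

\begin{theo}[Kropholler--Roller \cite{KR}]\label{t.KR}
Let $G$ be a $PD_n$ group and $D$ a $PD_{n-1}$ subgroup. Assume that some $D$-invariant subset $A\subset G/D$ is infinite, has infinite complement, and differs from each of its $G$-translates by a finite set. Then $G$ splits over a subgroup commensurable with $D$.
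\end{theo}

\begin{lemma}\label{l.avoid}
Let $D\subset\Gamma$ be a hypersurface group.
\begin{enumerate}
\item Commensurable hypersurface groups are avoided by the same subgroups.
\item If $\Gamma$ splits over $D$, then $H$ avoids $D$ if and only if $H$ fixes a point of the Bass--Serre tree.
\item If $D$ avoids itself, then $\Gamma$ splits over a hypersurface group commensurable with $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $D'$ has finite index in $D$, then $\QQ[\Gamma/D]$ is a direct summand of $\QQ[\Gamma/D']$. The inclusion is therefore injective on the cohomology of every subgroup, and bijective on $H^1(\Gamma;\cdot)$ by dimension. This gives (1). Item (2) is \eqref{e.fixed}.

For (3), choose a cocycle $c:\Gamma\to\QQ[\Gamma/D]$ which is not a coboundary and vanishes on $D$. View $c(g)$ as a finitely supported function on $\Gamma/D$, and let $\varphi(gD)$ be the value of $c(g^{-1})$ at the coset $D$. The cocycle identity shows that $\varphi$ is well defined and that $h\varphi-\varphi=c(h)$ for all $h\in\Gamma$. So $\varphi$ is $D$-invariant and varies along only finitely many edges of a Schreier graph of $\Gamma/D$. In particular it takes finitely many values. At least two values are taken infinitely often, since otherwise $c$ would be a coboundary. Theorem~\ref{t.KR}, applied to one of these level sets, gives a splitting over a group $D'$ commensurable with $D$.

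Since $n-1\geq3$ and $D'$ is torsion-free, Mostow rigidity embeds $D'$ as a uniform lattice in $\op{Isom}(\HH^{n-1})$. It preserves orientation by \eqref{e.top}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.criterion}]
Since $X$ is contractible, the sequence of $\Gamma$-modules
\[ 0\to C_2(X)\to C_1(X)\to\wt C_0(X)\to0 \]
is exact. As $n-2\geq2$, cyclic groups have no homology in degree $n-2$. Hence (a) and \eqref{e.duality} give
\[ H^2(\Gamma;C_2(X))=0,\qquad H^1(D;C_2(X))=0 \]
for every hypersurface group $D\subset\Gamma$.

By the first equality, $b_X$ lifts to a class $c\in H^1(\Gamma;C_1(X))$, which is nonzero by \eqref{e.fixed}. Write $c=c_1+\dots+c_k$, where the $c_i\in H^1(\Gamma;\QQ[\Gamma/D_i])$ are nonzero and correspond to distinct orbits of edges, with stabilizers $D_i$. By \eqref{e.duality} and (b), each $D_i$ is a hypersurface group. We obtain two facts.

-- \emph{A subgroup $H$ which avoids every $D_i$ fixes a point of $X$.} Indeed $c|_H=0$, hence $b_X|_H=0$.

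-- \emph{A hypersurface group $D$ which fixes a point of $X$ avoids every $D_i$.} Indeed $b_X|_D=0$, and the second equality shows that $H^1(D;C_1(X))\to H^1(D;\wt C_0(X))$ is injective. So $c|_D=0$.

In particular $D_i$ avoids itself. By Lemma~\ref{l.avoid}, $\Gamma$ splits over a hypersurface group $D_i'$ commensurable with $D_i$; let $T_i$ be the Bass--Serre tree. A subgroup fixes a point of $T_i$ exactly when it avoids $D_i$. The group $D_i'$ has a finite orbit in $X$, hence a fixed point. By the second fact it fixes a point in every $T_j$.

We combine these trees by standard refinement \cite[Proposition~2.2]{GL}. If the edge stabilizers of a tree $U$ fix points in a tree $U'$, there is a tree whose edge stabilizers fix an edge of $U$ or of $U'$, and in which a subgroup has a fixed point exactly when it has one in both $U$ and $U'$. By induction we get a tree in which a subgroup has a fixed point exactly when it avoids every $D_i$, and whose edge stabilizers lie in conjugates of the $D_i'$. Let $T$ be its minimal invariant subtree.

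The vertex stabilizers of $T$ fix points of $X$ by the first fact. By minimality, $\Gamma$ splits over each edge stabilizer $D$ of $T$, so $H_{n-1}(D;\QQ)\neq0$. Therefore $D$ has finite index in the conjugate of $D_i'$ which contains it.
\end{proof}

\section{Diverging arcs}\label{s.arcs}

\subsection{Known facts}\label{ss.facts}
We view $\AdS_{n+1}$ as the quadric $\sca{x}{x}=-1$ in $\RR^{2,n}$, and $\Ein_n$ as the space of isotropic rays. For $\rho$ quasi-Fuchsian, let $\hat\Lambda_\rho$ be the set of nonzero vectors lying over $\Lambda_\rho$. The following facts are in \cite{Bar07,BM,Bar15}.

-- The group $\Gamma$ is Gromov hyperbolic, and $\rho$ is discrete and faithful. A Cauchy hypersurface is a closed oriented $n$-manifold $M$ with fundamental group $\Gamma$, covered by $\RR^n$.

-- Two non-proportional vectors of $\hat\Lambda_\rho$ have negative product. A lifted Cauchy hypersurface accumulates exactly on $\Lambda_\rho$, and its points have negative product with all of $\hat\Lambda_\rho$.

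-- There is an equivariant homeomorphism $\partial\Gamma\to\Lambda_\rho$. For $\gamma\neq1$, the number $e^{\lambda_\rho(\gamma)}>1$ is a simple eigenvalue of $\rho(\gamma)$, larger in modulus than the others. It has an eigenvector in $\hat\Lambda_\rho$, which represents the attracting fixed point of $\gamma$.

-- If $\hat\Lambda_\rho$ does not span $\RR^{2,n}$, then $\rho$ is Fuchsian.

-- Quasi-Fuchsian representations form a union of connected components of $\Hom(\Gamma,\SO_0(2,n))$. This set is therefore closed and semi-algebraic.

From now on $n\geq3$. By Mostow rigidity, the Fuchsian representations, if any, form a single point of $\cQ_n(\Gamma)$. Since $\Gamma$ is hyperbolic and torsion-free, the centralizer of a nontrivial element is cyclic and malnormal, and nilpotent subgroups are cyclic.

\begin{lemma}\label{l.span}
If $\rho$ is quasi-Fuchsian but not Fuchsian, and $N$ is a nontrivial normal subgroup of $\Gamma$, then $\rho(N)$ spans $\op{End}(\RR^{2,n})$.
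\end{lemma}

\begin{proof}
Let $\xi^\pm\in\hat\Lambda_\rho$ represent the fixed points of a nontrivial $\gamma\in N$. The rank one operator $\sca{\xi^-}{\cdot}\,\xi^+$ is a limit of rescaled powers of $\rho(\gamma)$, so it lies in the span. Such pairs of fixed points are dense in $\partial\Gamma\times\partial\Gamma$, and $\hat\Lambda_\rho$ spans $\RR^{2,n}$.
\end{proof}

\begin{lemma}\label{l.arc}
If $\cQ_n(\Gamma)$ is not compact, there is a diverging arc.
\end{lemma}

\begin{proof}
Fix a finite generating set $S$ and put
\[ |\rho|=\inf_{g\in\OO(2,n)}\,\max_{s\in S}\|g\rho(s)g^{-1}\|. \]
This semi-algebraic function is upper semicontinuous, hence bounded on compact subsets of $\cQ_n(\Gamma)$. Its sublevel sets are relatively compact in $\cQ_n(\Gamma)$, because quasi-Fuchsian representations form a closed set. So it is unbounded. By semi-algebraic choice \cite{BCR} there is a semi-algebraic family $\rho_t$ of quasi-Fuchsian representations with $|\rho_t|\to\infty$ as $t\to0$. Near $0$ its entries are convergent Puiseux series. Replace $t$ by a suitable power.
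\end{proof}

\subsection{The building}
Fix a diverging arc. Let $K$ be the Henselian field of convergent real Laurent series, with its valuation $\op{val}$. As in \cite{CS}, the arc is a single representation of $\Gamma$ into $G=\SO(2,n)(K)$. Choose coordinates in which the quadratic form is $z_1z_{n+2}+z_2z_{n+1}+z_3^2+\dots+z_n^2$. For $x\in\RR^2$ put
\[ w(x)=(x_1,x_2,0,\dots,0,-x_2,-x_1). \]

The Bruhat--Tits building $\cB$ of $G$ is a complete $\op{CAT}(0)$ simplicial complex of dimension $2$ \cite{BT}. We subdivide it barycentrically. Every simplex can be moved by $G$ into the standard apartment $\RR^2$, and an element $h\in G$ fixes $x\in\RR^2$ if and only if
\begin{equation}\label{e.stab}
\op{val}(h_{ij})\geq w_i(x)-w_j(x)\quad\text{for all }i,j.
\end{equation}
A subgroup whose matrix entries have valuations bounded from below fixes a point of $\cB$.

The discreteness argument in the next lemma is the classical one for algebraic limits of Kleinian groups \cite{Chu}. Compare \cite{Pau97} for stabilizers in higher rank.

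\begin{lemma}\label{l.limit}
Let $H\subset\Gamma$ fix a simplex $\sigma$ of $\cB$. Then $\rho_t|_H$ converges, up to conjugacy in $\SO(2,n)$, to a representation $\bar\rho$. If $H$ is not cyclic, then:
\begin{enumerate}
\item $\bar\rho$ is discrete and faithful,
\item $\sigma$ is not a triangle,
\item if $\sigma$ is an edge, $\bar\rho$ takes values in $\RR^*\times\OO(1,n-1)$ or in $\op{GL}_2(\RR)\times\OO(n-2)$. The resulting action of $H$ on $\HH^{n-1}$, respectively $\HH^2$, is free and proper. The translation length of $\gamma$ for this action is at most $2\lambda_{\bar\rho}(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Conjugating by an element of $G$, we may assume that $\sigma$ lies in the standard apartment. Let $x$ be its barycenter and $a_t=\op{diag}(t^{w_i(x)})\in\SO(2,n)$. For $h$ in the image of $H$, the entries of $a_t^{-1}h(t)a_t$ are $t^{w_j(x)-w_i(x)}h_{ij}(t)$. They converge by \eqref{e.stab}, and this defines $\bar\rho$.

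Inequality \eqref{e.stab} holds at every point of $\sigma$. It is therefore strict at $x$ unless $w_i-w_j$ is constant on $\sigma$. Hence $\bar\rho(H)$ commutes with $\op{diag}(w(u))$ for every vector $u$ tangent to $\sigma$. If $\sigma$ is a triangle, it follows that $\bar\rho(H)\subset(\RR^*)^2\times\OO(n-2)$. If $\sigma$ is an edge, $\bar\rho(H)$ lies in a copy of one of the two groups in (3).

Assume that $H$ is not cyclic, and fix non-commuting elements $a,b\in H$. Suppose that $\bar\rho(h_k)\to1$ for some sequence $h_k\neq1$ in $H$, possibly constant. For $k$ large and then $t$ small, the conjugated representation $\rho_t$ sends $h_k$, $ah_ka^{-1}$ and $bh_kb^{-1}$ into a Zassenhaus neighborhood. As $\rho_t$ is discrete and faithful, these three elements generate a nilpotent group, hence a cyclic one. By malnormality, $a$ and $b$ lie in the cyclic centralizer of $h_k$. This contradiction proves (1).

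Since $H$ is torsion-free, $\bar\rho$ remains discrete and faithful when we discard the compact factor $\OO(n-2)$. As $H$ is not abelian, (2) follows.

In case (3) we now have a discrete embedding of $H$ into $L=\RR^*\times\OO(1,n-1)$ or $L=\op{GL}_2(\RR)$. The quotient of $L$ by its center is the isometry group of $\HH^{n-1}$ or of $\HH^2$. If elements $h_k\neq1$ tend to $1$ in this quotient, then $[a,h_k]$ and $[b,h_k]$ tend to $1$ in $L$. They are eventually trivial, and we reach the same contradiction. So the action is proper, and free because $H$ is torsion-free. Finally, a nonzero translation length is the logarithm of the modulus of an eigenvalue of $\bar\rho(\gamma)$, or of a ratio of two eigenvalues. This gives the last assertion.
\end{proof}

Since the arc diverges, the lemma shows that \emph{$\Gamma$ fixes no point of $\cB$.}

\subsection{Proof of Theorem~\ref{t.graph}}
Let $n\geq4$. We check that $X=\cB$ satisfies the hypotheses of Proposition~\ref{p.criterion}. Hypothesis (a) is Lemma~\ref{l.limit}(2). Let $D$ be an edge stabilizer with $H_{n-1}(D;\QQ)\neq0$. As $n-1\geq3$, it is not cyclic, and it cannot act freely and properly on $\HH^2$. By Lemma~\ref{l.limit}(3) it acts freely and properly on $\HH^{n-1}$. The quotient has nonzero top homology, so it is closed and orientable. This is (b).

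The quotient of the tree $T$ is the required graph of groups. It is finite because $T$ is minimal and $\Gamma$ is finitely generated. Vertex groups fix a point of $\cB$ and are not cyclic. Each edge group has a finite index subgroup which fixes an edge of $\cB$. Items (2) and (3) of the theorem now follow from Lemma~\ref{l.limit}.\qed

\section{Convex Cauchy hypersurfaces}\label{s.convex}

\subsection{Two metrics of negative curvature}
Let $\rho$ and $\Sigma$ be as in Theorem~\ref{t.length}. Such a hypersurface exists for every quasi-Fuchsian representation \cite[\S~3]{MST}. Let $x:\wt\Sigma\to\AdS_{n+1}$ be its equivariant embedding. Let $x^*:\wt\Sigma\to\AdS_{n+1}$ be the unit normal for which $\II=\sca{dx}{dx^*}$ is positive definite. Put
\[ \I=\sca{dx}{dx},\qquad\III=\sca{dx^*}{dx^*}. \]
Then $x^*$ is also a spacelike immersion, with unit normal $x$ and the same second fundamental form. Both metrics are complete by cocompactness, and have sectional curvature less than $-1$ by the Gauss equation.

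For $w\in\RR^{2,n}$, define functions on $\wt\Sigma$ by $\varphi_w=-\sca{w}{x}$ and $\varphi_w^*=-\sca{w}{x^*}$. Decomposing $w$ along $x$, $x^*$ and their common tangent space, we get
\begin{gather}
\op{Hess}_\I\varphi_w=\varphi_w\,\I+\varphi^*_w\,\II,\qquad
\op{Hess}_\III\varphi^*_w=\varphi^*_w\,\III+\varphi_w\,\II,\label{e.hess}\\
|d\varphi_w|_\I^2=|d\varphi_w^*|_\III^2=\sca{w}{w}+\varphi_w^2+(\varphi_w^*)^2.\label{e.grad}
\end{gather}
We will repeatedly use the elementary comparison
\begin{equation}\label{e.ode}
g''\geq g\text{ on }[0,d]\;\Longrightarrow\;g(d)\geq g(0)\cosh d+g'(0)\sinh d.
\end{equation}

\begin{lemma}\label{l.positive}
For all $y,z\in\wt\Sigma$,
\[ \cosh d_\I(y,z)\leq-\sca{x(y)}{x(z)},\qquad\cosh d_\III(y,z)\leq-\sca{x^*(y)}{x^*(z)}. \]
For $\xi\in\hat\Lambda_\rho$, the functions $\varphi_\xi$ and $\varphi^*_\xi$ are nonnegative.
\end{lemma}

\begin{proof}
A complete connected spacelike hypersurface of $\AdS_{n+1}$ is an entire acausal graph, so that any two of its points have product at most $-1$. This applies to $x^*$. Take $w=x^*(y)$. Then $\varphi_w^*>0$, while $\varphi_w$ and its differential vanish at $y$. By \eqref{e.hess} and \eqref{e.ode} along $\I$-geodesics issued from $y$, we get $\varphi_w\geq0$. Thus
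\[ \sca{x(z)}{x^*(y)}\leq0\quad\text{for all }y,z. \]
It follows that $\varphi_{x(y)}$ satisfies $g''\geq g$ along $\I$-geodesics. It equals $1$ at $y$, where it is critical, and \eqref{e.ode} gives the first inequality. The second is symmetric. Finally, $\xi$ is a limit of positive multiples of vectors $x(z)$, whence the last assertion.
\end{proof}

Applied to $y$ and $\gamma^ky$ with $k\to\infty$, the lemma gives the first inequality of Theorem~\ref{t.length}.

\subsection{The shadow of an axis}
Fix $\gamma\neq1$ and put $\lambda=\lambda_\rho(\gamma)$. Let $\xi^\pm\in\hat\Lambda_\rho$ be eigenvectors of $\rho(\gamma)$ for $e^{\pm\lambda}$, normalized by $\sca{\xi^+}{\xi^-}=-1/2$. The axis of $\rho(\gamma)$ is the spacelike geodesic
\[ p(s)=e^s\xi^++e^{-s}\xi^-. \]
The function $\varphi_{p(s)}$ is positive. It is proper, because $p(s)$ has negative product with every vector of $\hat\Lambda_\rho$. Its Hessian is positive definite by \eqref{e.hess}. It therefore has a unique critical point $y(s)$, which depends smoothly on $s$ and satisfies
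\[ y(s+\lambda)=\gamma\,y(s). \]
By \eqref{e.grad}, $y(s)$ is also a critical point of $\varphi^*_{p(s)}$. The critical values $m(s)=\varphi_{p(s)}(y(s))$ and $m^*(s)=\varphi^*_{p(s)}(y(s))$ are nonnegative, and
\[ m(s)^2+m^*(s)^2=1. \]
We show that $y(s)$ makes steady progress for $\I$ when $m$ is large, and for $\III$ when $m^*$ is large.

\begin{defi}
A parameter $s$ is \emph{$\I$-good} if $m(s)\geq1/\sqrt2$ and $|m'(s)|\leq1/100$. It is \emph{$\III$-good} if the same holds for $m^*$.
\end{defi}

\begin{lemma}\label{l.dense}
Every real number $s_0$ lies within $30$ of a good parameter.
\end{lemma}

\begin{proof}
One of $m(s_0)$, $m^*(s_0)$, say the first, is at least $1/\sqrt2$. Let $s$ maximize $m(s)-|s-s_0|/100$. Then $s$ is $\I$-good, and $|s-s_0|\leq100(1-1/\sqrt2)<30$.
\end{proof}

\begin{lemma}\label{l.progress}
If $s_1<\dots<s_k$ are $\I$-good and $s_{j+1}-s_j\geq5$ for all $j$, then
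\[ d_\I(y(s_1),y(s_k))\geq(k-1)/6. \]
The same holds for $\III$.
\end{lemma}

\begin{proof}
The argument is symmetric, so we treat $\I$ and write $d=d_\I$. Let $s$ be $\I$-good and $y=y(s)$. Consider the nonnegative functions
\[ u=e^s\varphi_{\xi^+},\quad v=e^{-s}\varphi_{\xi^-},\quad u^*=e^s\varphi^*_{\xi^+},\quad v^*=e^{-s}\varphi^*_{\xi^-}. \]
At the critical point $y$ we have
\[ \nabla u=-\nabla v,\quad u+v=m(s),\quad u-v=m'(s),\quad u^*+v^*=m^*(s). \]
Hence $u(y)$ and $v(y)$ are at least $0.348$. By \eqref{e.grad}, the norm $R=|\nabla u(y)|$ satisfies $R^2=u^2+(u^*)^2=v^2+(v^*)^2$ at $y$. One of $u^*(y)$, $v^*(y)$ is at most $m^*(s)/2$, so
\[ 4R^2\leq(m(s)+0.01)^2+m^*(s)^2\leq1.01^2,\qquad R\leq0.505. \]

Let $s'\geq s+5$ and $y'=y(s')$. Then $u(y')\leq e^{s-s'}m(s')\leq e^{-5}<0.007$. In particular $y'\neq y$. Let $d'=d(y,y')$, and let $e'$ be the unit vector at $y$ pointing to $y'$. The function $u$ satisfies $g''\geq g$ along geodesics, so \eqref{e.ode} gives
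\[ -\I(\nabla u,e')\sinh d'\geq u(y)\cosh d'-0.007\geq0.341\cosh d'. \]
Dividing by $R\sinh d'$, we see that the angle between $e'$ and $-\nabla u$ has cosine at least $\frac23\coth d'$. This angle is thus at most $\arccos\frac23$. Moreover $\tanh d'\geq\frac23$, that is, $\cosh d'\geq3/\sqrt5$.

Let now $s''\leq s-5$, $y''=y(s'')$ and $d''=d(y,y'')$. The same argument, with $v$ in place of $u$, shows that the direction of $y''$ makes an angle at most $\arccos\frac23$ with $-\nabla v=\nabla u$. Therefore the angle $\theta$ at $y$ between $y''$ and $y'$ is at least $\pi-2\arccos\frac23$, so $\cos\theta\leq\frac19$. Since the curvature is at most $-1$,
\begin{align*}
\cosh d(y'',y')&\geq\cosh d''\cosh d'-\tfrac19\sinh d''\sinh d'\\
&\geq\tfrac89\cdot\tfrac3{\sqrt5}\,\cosh d''\;\geq\;1.19\cosh d''.
\end{align*}
Apply this with $(s'',s,s')=(s_1,s_j,s_{j+1})$ for $2\leq j<k$. Together with $\cosh d(y(s_1),y(s_2))\geq3/\sqrt5$, it gives $\cosh d(y(s_1),y(s_k))\geq1.19^{k-1}$. The lemma follows, as $\log1.19>1/6$.
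\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.length}]
It remains to prove the second inequality. The path $y(s)$ is equivariant, so it stays at bounded distance from the axis of $\gamma$ for either metric, suitably parametrized. Hence there is a constant $C$ such that both $d_\I(y(s),y(s'))$ and $d_\III(y(s),y(s'))$ are at most
\[ \frac{|s-s'|}{\lambda}\max(\ell(\gamma),\ell^*(\gamma))+C. \]
For $j=1,\dots,2k$, choose a good parameter within $30$ of $65j$. These parameters are at least $5$ apart and lie in an interval of length $130k$. At least $k$ of them are good for the same metric. By Lemma~\ref{l.progress},
\[ \frac{k-1}6\leq\frac{130k}\lambda\max(\ell(\gamma),\ell^*(\gamma))+C. \]
Letting $k\to\infty$ gives $\lambda\leq780\max(\ell(\gamma),\ell^*(\gamma))$.
\end{proof}

\subsection{Two real trees}
Let $(\rho_t)$ be a diverging arc. Fix a sequence $t_k\to0$ and a nonprincipal ultrafilter $\omega$, and put $r_k=\log(1/t_k)$. The entries of $\rho_t(\gamma)$ are Laurent series, so
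\[ \nu(\gamma)=\lim_\omega\lambda_{\rho_{t_k}}(\gamma)/r_k \]
is finite. If $\nu(\gamma)=0$, the Laurent series $\op{tr}\rho_t(\gamma)$ has no pole.

\begin{prop}\label{p.trees}
There are isometric actions of $\Gamma$ on two $\RR$-trees $T$ and $T^*$ whose translation lengths satisfy
\[ \max(\ell_T,\ell_{T^*})\leq\nu\leq800\max(\ell_T,\ell_{T^*}). \]
\end{prop}

\begin{proof}
We use the construction of Bestvina and Paulin \cite{Bes,Pau88}. Choose a hypersurface $\Sigma_k$ for $\rho_{t_k}$, and consider the $\op{CAT}(-1)$ space $(\wt\Sigma_k,\I)$. Let $\delta_k=\inf_y\max_{s\in S}d(y,sy)$, and take a base point realizing this infimum up to $1$. If we divide the metrics by factors which tend to infinity and dominate $\delta_k$ up to a constant, the $\omega$-limit is an action on an $\RR$-tree. Its translation lengths are the limits of the rescaled translation lengths.

Suppose that $\lim_\omega\delta_k/r_k=\infty$. Rescaling by $\delta_k$ gives an action without fixed point. By the first inequality of Theorem~\ref{t.length}, all its translation lengths vanish. This is impossible for a finitely generated group. We may therefore rescale by $r_k$, which defines $T$. The metrics $\III$ define $T^*$ in the same way, and Theorem~\ref{t.length} passes to the limit.
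\end{proof}

\subsection{End of the proof of Theorem~\ref{t.main}}
By Lemma~\ref{l.arc} there is a diverging arc, and for $n\geq4$ we conclude by Theorem~\ref{t.graph}. Let $n=3$. The closed manifold $M$ is irreducible and its fundamental group is infinite and Gromov hyperbolic, so $M$ is hyperbolic by geometrization. In what follows, \emph{surface} means closed, connected, two-sided, embedded and incompressible surface in $M$. We need three classical results.

\begin{enumerate}
\item[(i)] A surface $F$ is either quasi-Fuchsian, or $\pi_1F$ is normal in $\Gamma$ with quotient $\ZZ$ or the infinite dihedral group (Thurston, Bonahon \cite{Bon}).
\item[(ii)] If $\Gamma$ acts on a simplicial tree without inversion and without fixed point, there is a surface whose fundamental group fixes an edge (Stallings, Epstein, Waldhausen; see \cite{CS}).
\item[(iii)] If $\Gamma$ acts on an $\RR$-tree and $\gamma$ has positive translation length, there is a disjoint union of surfaces off which $\gamma$ cannot be homotoped. This is due to Morgan and Shalen \cite{MS2}, who bound translation lengths from above by intersection numbers with a measured lamination carried by an incompressible branched surface; see also \cite[\S~4]{Mor}. These intersection numbers are limits of those of weighted incompressible surfaces \cite{Oer}.
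\end{enumerate}

Assume by contradiction that no surface is quasi-Fuchsian. Let $\Gamma'$ be the intersection of all subgroups of index at most $2$ in $\Gamma$, and let $N=[\Gamma',\Gamma']$. It is a non-cyclic normal subgroup of $\Gamma$. By (i), $N$ is contained in the fundamental group of every surface. Given a disjoint union of surfaces, an element of $N$ can thus be homotoped into one component, then pushed off. By (iii), $\ell_T$ and $\ell_{T^*}$ vanish on $N$. By Proposition~\ref{p.trees}, so does $\nu$. Hence the traces of elements of $N$ have nonnegative valuation.

For small $t$ the representation $\rho_t$ is not Fuchsian, since the arc diverges. By Lemma~\ref{l.span}, there are $\gamma_1,\dots,\gamma_{25}\in N$ whose images form a basis of the $5\times5$ matrices over $K$. The trace form is nondegenerate, so the entries of $\rho_t(\gamma)$ are fixed $K$-linear combinations of the $\op{tr}\rho_t(\gamma\gamma_i)$. Their valuations are therefore bounded from below on $N$, and $N$ fixes a point of $\cB$.

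The fixed set of $N$ is a convex $\Gamma$-invariant subcomplex of $\cB$. It contains no triangle by Lemma~\ref{l.limit}(2), so it is a simplicial tree. The group $\Gamma$ acts on it without fixed point. By (ii), there is a surface whose fundamental group $H$ fixes an edge of $\cB$. Let $\bar\rho$ be the limit of $\rho_t|_H$ given by Lemma~\ref{l.limit}. It induces a free and proper action of $H$ on $\HH^2$, which is cocompact since $H$ is a closed surface group.

By (i), $H$ is normal and some $a\in\Gamma$ has infinite order modulo $H$. Fix $\gamma\neq1$ in $H$. The elements $a^j\gamma a^{-j}$, $j\in\ZZ$, are pairwise non-conjugate in $H$. Indeed, otherwise the cyclic centralizer of $\gamma$ would contain an element of infinite order modulo $H$, which is impossible as $\gamma\in H$. These elements have the same spectral radius for every $\rho_t$, hence for $\bar\rho$. By Lemma~\ref{l.limit}(3), they give infinitely many closed geodesics of bounded length on the compact surface $H\backslash\HH^2$. This is a contradiction.

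So $M$ contains a quasi-Fuchsian surface, and $\Gamma$ splits over its fundamental group.\qed

\section{Flat conformal deformations}\label{s.conformal}

We prove Theorem~\ref{t.conformal}. The groups $\OO(1,n+1)$ and $\OO(2,n)$ are real forms of $\OO(n+2,\CC)$, and the two natural inclusions of $\Gamma$ are conjugate in the complex group. This is the algebraic side of the transition from hyperbolic to anti-de Sitter geometry \cite{Dan}. So the Fuchsian representation $\iota:\Gamma\to\SO_0(2,n)$ is a nonsingular point of $R=\Hom(\Gamma,\OO(n+2,\CC))$, and its orbit is not open. We assume that $\cQ_n(\Gamma)$ is compact, and derive a contradiction by an argument of Borsuk--Ulam type.

Let $Y=R/\!/\OO(n+2,\CC)$ be the character variety, defined over $\RR$ by the traces. Let $Y_0\subset Y(\RR)$ be the set of characters of quasi-Fuchsian representations. It is compact and semi-algebraic. Let $y_0$ be the character of $\iota$.

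\subsection{Away from the Fuchsian point}
By Lemma~\ref{l.span}, a quasi-Fuchsian representation is either conjugate to $\iota$, or absolutely irreducible with character different from $y_0$. Over irreducible characters, $R\to Y$ is a principal bundle for $\OO(n+2,\CC)/\{\pm1\}$ \cite{Lun}. It thus has local sections through each real point. Consequently $Y_0\setminus\{y_0\}$ is open in $Y(\RR)$.

Two absolutely irreducible representations into $\OO(2,n)$ with the same character are conjugate by a real matrix, which multiplies the quadratic form by a constant. The constant is positive since $n\neq2$. They are therefore conjugate by an element of $\OO(2,n)$, unique up to sign. Let $\OO^\uparrow\subset\OO(2,n)$ be the subgroup of index two preserving time orientation, that is, the orientation of negative definite $2$-planes. It contains $-1$. Hence the $\OO^\uparrow$-conjugacy classes of non-Fuchsian quasi-Fuchsian representations form a double cover of $Y_0\setminus\{y_0\}$. Let
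\[ \alpha\in H^1(Y_0\setminus\{y_0\};\ZZ/2) \]
be the class of this cover.

\subsection{Near the Fuchsian point}
The stabilizer of $\iota$ is generated by $-1$ and by the reflection $\tau$ in the timelike vector fixed by $\iota(\Gamma)$. This reflection reverses time orientation. By Calabi--Weil rigidity $H^1(\Gamma;\mathfrak{so}(1,n))=0$. So
\[ H^1(\Gamma;\mathfrak{so}(2,n))=H^1(\Gamma;\RR^{1,n}), \]
and $\tau$ acts on this space by $-1$.

Since $\iota$ is nonsingular, a $\tau$-invariant real analytic slice transverse to its orbit is a ball in $\RR^d$, with $d\geq1$. Its tangent space embeds in the cohomology group above, so we can choose coordinates in which $\tau=-1$. By Luna's slice theorem \cite{Lun}, the germ of $Y$ at $y_0$ is that of $\CC^d/\{\pm1\}$ at the origin. In particular a unique irreducible component $Y'$ of $Y$ passes through $y_0$. It has dimension $d$ and is defined over $\RR$.

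Points of the real slice are quasi-Fuchsian. Conversely, let $\rho_k$ be quasi-Fuchsian representations whose characters tend to $y_0$. By compactness of $\cQ_n(\Gamma)$, they converge to $\iota$ up to conjugacy, so they are eventually conjugate to points of the real slice. Thus $Y_0$ is modelled near $y_0$ on $\RR^d/\{\pm1\}$, the cone over $\RR P^{d-1}$. Since $\tau\notin\OO^\uparrow$, our double cover restricts there to $\mathbb S^{d-1}\to\RR P^{d-1}$.

\subsection{End of the proof of Theorem~\ref{t.conformal}}
Triangulate the compact semi-algebraic set $W=Y'\cap Y_0$, with $y_0$ as a vertex. The set $W\setminus\{y_0\}$ is open in the real algebraic set $Y'(\RR)$, of dimension $d$. By Sullivan's theorem, links in a real algebraic set have even Euler characteristic \cite[\S~11.2]{BCR}. Hence every $(d-1)$-simplex of $W$, other than $y_0$ itself when $d=1$, is a face of an even number of $d$-simplices.

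It follows that the sum of the $d$-simplices not containing $y_0$ is a mod $2$ chain in $W\setminus\{y_0\}$ whose boundary is the link of $y_0$. So $\alpha^{d-1}$ vanishes on this link. But the link represents the fundamental class of $\RR P^{d-1}$, on which $\alpha^{d-1}$ is nonzero. This contradiction shows that $\cQ_n(\Gamma)$ is not compact.\qed

\section{Conclusion}

\subsection{On the hypotheses}
Acausality is needed in Theorem~\ref{t.main}. Let $n\geq4$, and let $\Gamma$ be the product of torsion-free uniform lattices of $\SO_0(1,2)$ and $\SO_0(1,n-2)$. Its representations into $\SO_0(1,2)\times\SO_0(1,n-2)$ as a lattice are holonomies of spatially compact spacetimes \cite{Bar07}, and they diverge with the first factor. Yet $\Gamma$ contains no hypersurface group. Such a subgroup contains no $\ZZ^2$, so it would embed in one factor, which is excluded by dimension.

The target group also matters. Some non-Haken hyperbolic $3$-manifolds have a smooth curve of deformations in $\op{SL}_4(\RR)$ \cite{CLT}, so Theorem~\ref{t.conformal} has no analogue for real projective structures.

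\subsection{Singular points}
Scannell \cite{Sca00} found a non-Haken hyperbolic $3$-manifold with $H^1(\Gamma;\RR^{1,3})\neq0$. By Theorem~\ref{t.conformal}, every such manifold has infinitesimal deformations which are not integrable. At a singular point the link may be null-homologous, for instance when two branches cross, and the argument of \S~\ref{s.conformal} stops.

\begin{question}
If $\Gamma$ is the fundamental group of a closed non-Haken hyperbolic $3$-manifold, is $\cQ_3(\Gamma)$ finite?
\end{question}

\subsection{The edge groups}
For $n=3$ we obtained a quasi-convex surface group. For $n\geq4$ we identified the edge groups up to isomorphism, but we did not control their distortion in $\Gamma$.

\begin{question}
Are the edge groups of Theorem~\ref{t.graph} quasi-convex in $\Gamma$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Bar07} T. Barbot, \emph{Quasi-Fuchsian AdS representations are Anosov}, arXiv:0710.0969.

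\bibitem{Bar15} T. Barbot, \emph{Deformations of Fuchsian AdS representations are quasi-Fuchsian}, J. Differential Geom. 101 (2015), 1--46.

\bibitem{Open} T. Barbot, F. Bonsante, J. Danciger, W. Goldman, F. Gu\'eritaud, F. Kassel, K. Krasnov, J.-M. Schlenker, A. Zeghib, \emph{Some open questions on anti-de Sitter geometry}, arXiv:1205.6103.

\bibitem{BM} T. Barbot, Q. M\'erigot, \emph{Anosov AdS representations are quasi-Fuchsian}, Groups Geom. Dyn. 6 (2012), 441--483.

\bibitem{Bes} M. Bestvina, \emph{Degenerations of the hyperbolic space}, Duke Math. J. 56 (1988).

\bibitem{BK} J. Beyrer, F. Kassel, \emph{$\HH^{p,q}$-convex cocompactness and higher higher Teichm\"uller spaces}, Geom. Funct. Anal. 35 (2025), 1223--1312.

\bibitem{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{Bon} F. Bonahon, \emph{Bouts des vari\'et\'es hyperboliques de dimension 3}, Ann. of Math. 124 (1986).

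\bibitem{BT} F. Bruhat, J. Tits, \emph{Sch\'emas en groupes et immeubles des groupes classiques sur un corps local, II: groupes unitaires}, Bull. Soc. Math. France 115 (1987).

\bibitem{BIPP} M. Burger, A. Iozzi, A. Parreau, M. B. Pozzetti, \emph{The real spectrum compactification of character varieties}, arXiv:2311.01892.

\bibitem{Chu} V. Chuckrow, \emph{On Schottky groups with applications to Kleinian groups}, Ann. of Math. 88 (1968).

\bibitem{CLT} D. Cooper, D. Long, M. Thistlethwaite, \emph{Flexing closed hyperbolic manifolds}, Geom. Topol. 11 (2007).

\bibitem{CS} M. Culler, P. Shalen, \emph{Varieties of group representations and splittings of 3-manifolds}, Ann. of Math. 117 (1983).

\bibitem{Dan} J. Danciger, \emph{A geometric transition from hyperbolic to anti-de Sitter geometry}, Geom. Topol. 17 (2013).

\bibitem{Dia} B. Diallo, \emph{Prescribing metrics on the boundary of convex cores of globally hyperbolic maximal compact AdS 3-manifolds}, arXiv:1303.7406.

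\bibitem{GL} V. Guirardel, G. Levitt, \emph{JSJ decompositions of groups}, Ast\'erisque 395 (2017).

\bibitem{JM} D. Johnson, J. Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete groups in geometry and analysis, Progr. Math. 67, 1987.

\bibitem{Kap} M. Kapovich, \emph{Deformations of representations of discrete subgroups of $\SO(3,1)$}, Math. Ann. 299 (1994).

\bibitem{KR} P. Kropholler, M. Roller, \emph{Splittings of Poincar\'e duality groups}, Math. Z. 197 (1988).

\bibitem{LM} G.-S. Lee, L. Marquis, \emph{Anti-de Sitter strictly GHC-regular groups which are not lattices}, Trans. Amer. Math. Soc. 372 (2019).

\bibitem{Lun} D. Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).

\bibitem{Mess} G. Mess, \emph{Lorentz spacetimes of constant curvature}, Geom. Dedicata 126 (2007).

\bibitem{MST} D. Monclair, J.-M. Schlenker, N. Tholozan, \emph{Gromov--Thurston manifolds and anti-de Sitter geometry}, arXiv:2310.12003.

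\bibitem{Mor} J. Morgan, \emph{$\Lambda$-trees and their applications}, Bull. Amer. Math. Soc. 26 (1992), 87--112.

\bibitem{MS1} J. Morgan, P. Shalen, \emph{Valuations, trees, and degenerations of hyperbolic structures, I}, Ann. of Math. 120 (1984).

\bibitem{MS2} J. Morgan, P. Shalen, \emph{Degenerations of hyperbolic structures, II and III}, Ann. of Math. 127 (1988).

\bibitem{Oer} U. Oertel, \emph{Measured laminations in 3-manifolds}, Trans. Amer. Math. Soc. 305 (1988), 531--573.

\bibitem{Par} A. Parreau, \emph{Compactification d'espaces de repr\'esentations de groupes de type fini}, Math. Z. 272 (2012).

\bibitem{Pau88} F. Paulin, \emph{Topologie de Gromov \'equivariante, structures hyperboliques et arbres r\'eels}, Invent. Math. 94 (1988).

\bibitem{Pau97} F. Paulin, \emph{D\'eg\'en\'erescence de sous-groupes discrets de groupes de Lie semi-simples et actions de groupes sur les immeubles affines}, C. R. Acad. Sci. Paris 324 (1997).

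\bibitem{PSS} R. Prosanov, J.-M. Schlenker, G. A. Smith, \emph{On $(2,1)$-dimensional anti-de Sitter spacetimes with convex boundary}, arXiv:2610.05506.

\bibitem{Sca00} K. Scannell, \emph{Infinitesimal deformations of some $\SO(3,1)$ lattices}, Pacific J. Math. 194 (2000).

\bibitem{Sca02} K. Scannell, \emph{Local rigidity of hyperbolic 3-manifolds after Dehn surgery}, Duke Math. J. 114 (2002).

\end{thebibliography}

\end{document}
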